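\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\dRB}{{\rm dRB}}
\newcommand{\der}{{\rm der}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
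\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dist}{dist}

\title[Hodge defects and algebraic independence]{Hodge defects and measures of algebraic independence for the periods of abelian varieties and $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove lower bounds in the direction of a quantitative form of the Grothendieck period conjecture. Let $A$ be an abelian variety of dimension $g$ over $\Qb$, and let $U$ be a semistable subspace of $H_1(A,\Q)$, of dimension $w$ and codimension $c$, whose complex span in $\Lie A_\C$ has real dimension $w+\delta$. We show that the periods of $U$ stay away from every arithmetic subvariety of dimension less than $wc/(g\delta)$, with a bound that is linear in the height and polynomial in the degree of the subvariety.

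This gives measures of algebraic independence in large dimension for varieties without complex multiplication. They hold in dimension less than $g$ for simple abelian varieties of signature $(g-1,1)$ over an imaginary quadratic field, and in dimension less than $\sqrt N$ for all $K3$ surfaces, hyperk\"ahler varieties and cubic fourfolds whose transcendental lattice has rank $N\geq 4$. We also deduce that, outside two explicit families, the de Rham--Betti classes on the powers of a $K3$ surface are Hodge classes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

All number fields, and their union $\Qb$, are taken inside $\C$.

Let $A$ be an abelian variety over $\Qb$. The transcendence input of Bost and Charles \cite{BC} is of the following kind: a subspace $U$ of $H_1(A,\Q)$ whose position in de Rham homology is algebraic comes from an abelian subvariety. The present work studies the subspaces $U$ that \emph{almost} come from an abelian subvariety, in the sense that the complex structure moves few of their directions. We show that their position is highly transcendental, and we measure this.

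Such subspaces exist in the homology of abelian varieties of unitary type and of Kuga--Satake varieties. This is the source of our applications.

\section{Introduction}

\subsection{The property $MAI(\kappa)$}

\subsubsection{Measures of algebraic independence}
The Grothendieck period conjecture predicts which subvarieties over $\Qb$ contain a given period matrix \cite[Section 2.2]{BC}. Its quantitative counterpart asks how close the other subvarieties can come to this matrix.

Let $K$ be a number field and $Y$ an integral closed subscheme of $\PP^q_K$. We write $h(Y)$ for the logarithmic Weil height of its Chow form. For $\omega\in\C^q$, we write $\dist(\omega,Y)$ for the projective distance from $(1:\omega)$ to $Y(\C)$.

\begin{definition}
Let $\kappa>0$. A point $\omega\in\C^q$ satisfies $MAI(\kappa)$ if, for every number field $K$, there is a constant $C$ such that every integral $Y\subset\PP^q_K$ of dimension $k<\kappa$ and degree $d$ satisfies
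\begin{equation}\label{MAI}
\log\dist(\omega,Y)\geq -C\bigl(\Delta^{k+1}h(Y)+\Delta^{\kappa+3}\bigr),
\qquad\text{where }\Delta:=(d\log 3d)^{1/(\kappa-k)}.
\end{equation}
\end{definition}

This property becomes stronger as $\kappa$ grows. Applied to the Zariski closure of $\omega$, it shows that \emph{at least $\kappa$ coordinates of $\omega$ are algebraically independent}. For $k=0$, it says that every algebraic point $\alpha$ of degree $d$ and absolute logarithmic height $h(\alpha)$ satisfies
$$\log|\omega-\alpha|\geq -C\bigl((d\log 3d)^{1/\kappa}\,d\,h(\alpha)+(d\log 3d)^{1+3/\kappa}\bigr).$$

\subsubsection{Earlier work}\label{earlier}
By the periods of an abelian variety we always mean those of the first and of the second kind. Chudnovsky proved that two of them are algebraically independent \cite{Ch}, and Grinspan gave corresponding measures of approximation \cite{Gr}; see the survey \cite{W06}. The general theory of large transcendence degree on algebraic groups is due to Philippon and Waldschmidt \cite{P1,W86}, and the idea that the periods contained in an analytic subgroup improve the estimates is present in \cite{W86}.

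Concerning de Rham--Betti classes, Bost and Charles treat divisors on abelian and hyperk\"ahler varieties \cite{BC}. Kreutz, Shen and Vial treat products of elliptic curves and, for the known hyperk\"ahler varieties, codimension $2$, as well as all powers when the transcendental lattice has rank at most $4$ \cite{KSV}. Ji treats the weights for all abelian varieties, and some abelian fourfolds \cite{J1,J2}.

A manuscript of December 2026 \cite[Theorem 7.3]{O1} announces a description of the polynomial relations between periods in terms of $2$-adic monodromy. We know it only through papers that quote it, such as \cite{Wa}, and we do not use it. Together with the Mumford--Tate conjecture, which is known for $K3$ surfaces, it would imply the \emph{qualitative} statements below, namely the bounds on transcendence degrees and item 4. As quoted, it gives no lower bound for a nonzero quantity. To our knowledge, the measures in items 1--3 are new.

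\subsection{Summary of the results}\label{summary}
\mbox{}

{\bf 1.} \emph{The general inequality} (Theorem \ref{main}). Let $A$ be an abelian variety of dimension $g$ over $\Qb$. Let $U\subset H_1(A,\Q)$ be a semistable subspace of dimension $w$, codimension $c$ and Hodge defect $\delta$ (Definition \ref{defect}). Then any family of numbers that determines the position of $U$ in de Rham homology satisfies $MAI(\kappa)$, with
$$\kappa=\frac{wc}{g\delta}.$$

{\bf 2.} \emph{Abelian varieties of unitary type} (Corollary \ref{Picard}). If $A$ is simple and an imaginary quadratic field acts on it with signature $(g-e,e)$, where $1\leq e<g/2$, then the period matrix of $A$ satisfies $MAI(g/e)$. Theorem \ref{unitary} deals with arbitrary CM fields.

{\bf 3.} \emph{$K3$ surfaces} (Theorem \ref{K3}). Let $X$ be a $K3$ surface, a hyperk\"ahler variety or a smooth cubic fourfold over $\Qb$, with transcendental lattice of rank $N\geq4$. Then its period matrix, normalized to weight $0$, satisfies $MAI(\sqrt N)$. If $N\geq18$, it satisfies $MAI(\kappa)$ for some $\kappa>5$. Thus every $K3$ surface over $\Qb$ of Picard number at most $4$ has six algebraically independent periods.

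{\bf 4.} \emph{De Rham--Betti classes} (Corollary \ref{powers}). On all powers of a CM abelian variety, they are Hodge classes. The same holds for $K3$ surfaces and cubic fourfolds outside two explicit families.

We do not prove the period conjecture itself. Without complex multiplication, our $\kappa$ is in general much smaller than the dimension of the Mumford--Tate group, so that \eqref{MAI} does not bound every nonzero polynomial in the periods from below.

\subsection{Organization of the paper}
Section 2 introduces the Hodge defect and semistability, and relates the position of a subspace to the torsor of periods.

Section 3 contains the tools from transcendence theory. The main one is a criterion for algebraic independence that applies to an injective matrix of polynomials which, at one point, is very close to a matrix of small rank.

In Section 4, we prove the general inequality. The matrix consists of Taylor coefficients of functions that are periodic under a lattice of $U$. The quotient of the complex span of $U$ by this lattice has only $\delta$ noncompact real directions, and this forces the approximate rank to be small.

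Section 5 constructs subspaces of small defect, and Section 6 concerns de Rham--Betti classes.

\section{Rational subspaces of homology and the torsor of periods}

\subsection{Hodge defect and semistability}
Let $A$ be an abelian variety of dimension $g$ over $\Qb$, and let $V:=H_1(A(\C),\Q)$. The identification of $V_\R$ with $\Lie A_\C$ endows $V_\R$ with a complex structure $J$. The Hodge substructures of $V$ are the spaces $V_B:=H_1(B(\C),\Q)$, where $B$ is an abelian subvariety.

\begin{definition}\label{defect}
Let $U\subset V$ be a $\Q$-subspace of dimension $w>0$ and codimension $c>0$. Its \emph{Hodge defect} is
$$\delta(U):=\dim_\R(U_\R+JU_\R)-w,$$
that is, the rank of $J:U_\R\to V_\R/U_\R$. The \emph{slope} of a nonzero Hodge substructure $V'$ is $\dim(U\cap V')/\dim V'$. We call $U$ \emph{semistable} if no slope exceeds $w/2g$, and we then put
$$\kappa(U):=\frac{wc}{g\,\delta(U)}.$$
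\end{definition}

A semistable subspace is not a Hodge substructure, so its defect is positive.

\begin{lemma}\label{ss}
\begin{enumerate}
\item There is a largest Hodge substructure $V^{\max}$ of maximal slope, and $U$ is semistable if and only if $V^{\max}=V$.
\item If $U$ is semistable, then $U_\C$ has a neighbourhood in the Grassmannian of $V_\C$ all of whose points $U'$ satisfy, for every abelian subvariety $B$,
\begin{equation}\label{ssineq}
\dim V_\C/(U'+V_{B,\C})\leq \frac cg\,\dim A/B.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The function $V'\mapsto\dim(U\cap V')$ is supermodular. So the sum of two substructures of maximal slope has maximal slope, whence (1).

The Hodge substructures are the submodules of $V$ under the commutant $\mathcal R$ of $\End(A)$. The argument above applies to $U_\C$ and to the $\mathcal R_\C$-submodules of $V_\C$. The largest one of maximal slope is stable under $\Aut(\C)$, hence rational, hence equal to $V_\C$. Therefore $\dim(U_\C\cap V')\leq\frac{w}{2g}\dim V'$ for all $\mathcal R_\C$-submodules $V'$. These submodules form a compact subset of a union of Grassmannians, and the dimension of an intersection is upper semicontinuous. So the inequalities persist for $U'$ near $U_\C$. For $V'=V_{B,\C}$, they amount to \eqref{ssineq}.
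\end{proof}

\subsection{Fields of definition}
Let $V_\dR$ be the dual of $H^1_\dR(A/\Qb)$. We identify $V_\dR\otimes\C$ with $V_\C$. Fields of definition of subspaces of $V_\C$ will refer to the $\Qb$-structure $V_\dR$.

Let $\cA$ be the Tannakian category of rational Hodge structures generated by the abelian varieties over $\Qb$. Hodge classes on abelian varieties are absolute \cite{D82}, so every $H$ in $\cA$ has a well-defined de Rham--Betti realization. We write $\omega_H$ for its period matrix in any pair of bases. It is a complex point of a $\Qb$-torsor $\Omega_H$ under the Mumford--Tate group $\MT(H)$.

\begin{lemma}\label{field}
Let $H\in\cA$. Assume that $U$ is stable under the identity component $N^\circ$ of the kernel of $\MT(V\oplus H)\to\MT(H)$. Then $U_\C$ is defined over the algebraic closure of $\Qb(\omega_H)$.
\end{lemma}

\begin{proof}
Transporting $U$ to $V_\dR$ defines a $\Qb$-morphism from $\Omega_{V\oplus H}$ to a Grassmannian. It factors through $\Omega_{V\oplus H}/N^\circ$, which is finite over $\Omega_H$.
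\end{proof}

\begin{lemma}\label{descent}
Let $B$ be a complex abelian variety. If the Hodge structure $\mathfrak m:=\Lie\MT(B)^\der$ belongs to $\cA$, then $B$ has a model over $\Qb$.
\end{lemma}

\begin{proof}
Let $s\in\Aut(\C/\Qb)$. By \cite{D82}, conjugation by $s$ is compatible with Hodge classes and fixes the objects of $\cA$. So $\Lie\MT(B^s)^\der\simeq\mathfrak m$ as Hodge structures.

A Hodge structure $h:\mathbb S\to M_\R$ with reductive Mumford--Tate group $M$ is determined by its action on $\Lie M^\der$ and its projection to $M/M^\der$. There are only countably many $\Q$-groups $M\subset GL_{2\dim B}$, isomorphisms $\Lie M^\der\simeq\mathfrak m$, and morphisms from $\mathbb S$ to a torus. Hence the $B^s$ fall into countably many isomorphism classes, and the moduli point of $B$, for any polarization, is algebraic.
\end{proof}

\section{A criterion for algebraic independence and a zero estimate}

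\subsection{Elimination theory}\label{elim}
Fix a number field $K$ and a point $\omega\in\C^q$. Nesterenko attaches to an equidimensional effective cycle $Z$ in $\PP^q_K$ a number $|Z(\omega)|\geq0$, the normalized value of its Chow form at $(1:\omega)$. For a form $Q$, put $\|Q\|_\omega:=|Q(1,\omega)|\,|Q|^{-1}|(1,\omega)|^{-\deg Q}$, with sup norms. We use the following facts, in which $\gamma$ depends only on $q$ and $K$ \cite[Chapter 3, 4.7, 4.10, 4.11 and 4.13]{NP}.

\begin{itemize}
\item[(N1)] If $Z=\sum n_iY_i$ with the $Y_i$ integral, then
$$\sum n_ih(Y_i)\leq h(Z)+\gamma\deg Z,\qquad \sum n_i\log|Y_i(\omega)|\leq\log|Z(\omega)|+\gamma\deg Z.$$
\item[(N2)] Let $Y$ be integral of dimension $k$, and let $Q$ be a form over $K$ that does not vanish identically on $Y$. Put $b:=h(Y)\deg Q+h(Q)\deg Y+\deg Y\deg Q$. There is a cycle $Z$ of dimension $k-1$, with support $Y\cap\{Q=0\}$, such that
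$$\deg Z\leq\deg Y\deg Q,\qquad h(Z)\leq\gamma b,\qquad\log|Z(\omega)|\leq\log\eta+\gamma b.$$
Here $\eta=\|Q\|_\omega$ if $\dist(\omega,Y)<\|Q\|_\omega$, and $\eta=|Y(\omega)|$ otherwise. If $k=0$, the last inequality holds with $|Z(\omega)|=1$.
\item[(N3)] If $Y$ is integral of dimension $k$, then
\begin{gather*}
\log|Y(\omega)|\leq\log\dist(\omega,Y)+\gamma\deg Y,\\
(k+1)\deg Y\cdot\log\dist(\omega,Y)\leq\log|Y(\omega)|+\gamma(h(Y)+\deg Y).
\end{gather*}
\end{itemize}

The case $Y=\PP^q$ is included by appending a zero coordinate to $\omega$. By (N1), it suffices to check \eqref{MAI} over sufficiently large number fields.

\begin{lemma}\label{finite}
Let $\xi$ be algebraic over $\Qb(\omega)$. If $(\omega,\xi)$ satisfies $MAI(\kappa)$, then so does $\omega$.
\end{lemma}

\begin{proof}
Enlarge $K$, and choose $Q\in K[y,x]$ with $Q(\omega,\xi)=0\neq\partial_xQ(\omega,\xi)$. Suppose that $Y$ has a point $y$ at a small distance $\rho$ from $\omega$. By the implicit function theorem, $Q$ has a zero $(y,x)$ at distance $O(\rho)$ from $(\omega,\xi)$, at which $\partial_xQ\neq0$. The cone over $Y$ in $\PP^{q+1}$ has degree $d=\deg Y$ and height $O(h(Y)+d)$, and $Q$ does not vanish identically on it. By (N1) and (N2), $(y,x)$ lies on an integral subscheme of dimension $\dim Y$, degree $O(d)$ and height $O(h(Y)+d)$. We apply \eqref{MAI} to this subscheme.
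\end{proof}

\subsection{Matrices of small approximate rank}
The \emph{size} of a polynomial over $\cO_K$ is the largest modulus of a conjugate of one of its coefficients.

\begin{proposition}\label{criterion}
Let $\omega\in\C^q$, $r>0$ and $\varepsilon:=2^{-q-1}$. There is a constant $B=B(K,\omega,r)$ with the following property. Let $D,\nu\geq1$ be integers, and let $\Upsilon\geq\tau\geq D+\log\nu$. Let $\bM$ be a matrix with $\nu$ columns, whose entries lie in $\cO_K[y_1,\dots,y_q]$ and have degree at most $D$ and size at most $e^\tau$. Assume that:
\begin{enumerate}
\item[(a)] $\bM(y)$ is injective whenever $|y-\omega|\leq r$;
\item[(b)] $|\bM(\omega)p|\leq e^{-\Upsilon}|p|$ for all $p$ in a subspace $\mathcal K\subset\C^\nu$ of codimension at most $\varepsilon\nu$.
\end{enumerate}
For $Y\subset\PP^q_K$ integral of dimension $k$, put $\ell(Y):=D^{k+1}h(Y)+D^k\tau\deg Y$. If $B\ell(Y)\leq\Upsilon$, then
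$$\log\dist(\omega,Y)\geq-B\ell(Y).$$
\end{proposition}

In Step 1 below, a minor of maximal modulus selects the equations to be solved. The differentiation in Step 2 is a device of Chudnovsky, and Step 3 is the usual induction of Philippon and Nesterenko \cite{P1,NP}.

\begin{proof}
Implied constants depend only on $K$, $\omega$ and $r$.

\emph{Step 1: choice of rows.} Let $m_i$ be the rows of $\bM$. By (b) and the Hahn--Banach theorem, $m_i(\omega)$ differs by a linear form of norm at most $e^{-\Upsilon}$ from a form $m_i'$ that vanishes on $\mathcal K$. The $m'_i$ span a space of dimension at most $\varepsilon\nu$. Among the bases $(m'_j)_{j\in I}$ of this space, choose one whose determinant has maximal modulus. By Cramer's rule, every $m_i'$ has coordinates of modulus at most $1$ in this basis. Hence, for all $i$ and all $p\in\C^\nu$,
\begin{equation}\label{rows}
|m_i(\omega)p|\leq\sum_{j\in I}|m_j(\omega)p|+(\nu+1)e^{-\Upsilon}|p|.
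\end{equation}

\emph{Step 2: construction of polynomials.} We look for $p\in\cO_K[y]^\nu$, of degree at most $D$ in each variable, such that $m_jp=0$ identically for $j\in I$. There are $\nu(D+1)^q$ unknowns and at most $\varepsilon\nu(2D+1)^q\leq\frac12\nu(D+1)^q$ equations. Siegel's lemma gives a nonzero solution of size $e^{O(\tau)}$.

Let $y$ be a point with $|y-\omega|\leq r$. Choose a multi-index $\mu$ of minimal length such that $p_\mu:=\partial^\mu p/\mu!$ is nonzero at $y$. By the Leibniz rule, $m_j(y)p_\mu(y)=0$ for $j\in I$. Hence $|m_j(\omega)p_\mu(\omega)|\leq e^{O(\tau)}|y-\omega|$ for these $j$. By (a), some $Q:=m_ip_\mu$ is nonzero at $y$. In view of \eqref{rows}, we have found $Q\in\cO_K[y]$, of degree $O(D)$ and size $e^{O(\tau)}$, such that
\begin{equation}\label{Q}
Q(y)\neq0,\qquad|Q(\omega)|\leq e^{O(\tau)}\max(|y-\omega|,e^{-\Upsilon}).
\end{equation}

\emph{Step 3: induction on $k$.} We construct constants $B_k$ such that $B_k\ell(Y)\leq\Upsilon$ implies $\log|Y(\omega)|\geq-B_k\ell(Y)$ in dimension $k$. Put $\Sigma:=B_k\ell(Y)$, and suppose that $\Sigma\leq\Upsilon$ and $|Y(\omega)|<e^{-\Sigma}$.

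By (N3), the distance $\rho:=\dist(\omega,Y)$ satisfies $(k+1)\log\rho\leq-(B_k-\gamma)\tau$. If $B_k$ is large, a point $y$ of $Y(\C)$ nearest to $\omega$ thus lies in the ball of radius $r$, and $|y-\omega|=O(\rho)$. Take $Q$ as in \eqref{Q} and homogenize it in degree $(q+1)D$. Its coefficients are algebraic integers, so $|Q^2|\geq e^{-O(\tau)}$. For $B_k$ large, we get
$$\|Q^2\|_\omega\leq e^{O(\tau)}\max(\rho,e^{-\Sigma})^2\leq\max(\rho,e^{-\Sigma}).$$
Apply (N2) to $Y$ and $Q^2$. In both cases $\eta\leq e^{-\Sigma}$, so
$$\log|Z(\omega)|\leq-(B_k-O(1))\,\ell(Y).$$
If $k=0$, this is absurd for $B_0$ large. If $k\geq1$, write $Z=\sum n_iY_i$. By (N1) and (N2), $\sum n_i\ell(Y_i)=O(\ell(Y))$. If $B_k/B_{k-1}$ is large, the induction hypothesis applies to each $Y_i$. Then (N1) gives $\log|Z(\omega)|\geq-O(B_{k-1})\ell(Y)$, again a contradiction.

The first inequality of (N3) concludes the proof.
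\end{proof}

\subsection{The zero estimate}
We need Philippon's zero estimate \cite{P2} for an arbitrary polarization, as in the work of Nakamaye \cite{Na}. We recall the argument, in order to make its uniformity apparent.

\begin{proposition}\label{zero}
Let $G$ be a connected commutative complex algebraic group of dimension $n$, with a smooth projective equivariant compactification $\overline G$. Let $\cM$ be an ample line bundle on $\overline G$, such that all line bundles algebraically equivalent to $\cM$ are globally generated and have no higher cohomology. Let $W\subset\Lie G$ be a subspace and $S\geq1$ an integer. Assume that the derivatives along $W$, of order at most $nS$, of some nonzero section $s$ of $\cM$ vanish at $0$. Then there is a connected algebraic subgroup $G'\neq G$ such that
$$\binom{S+\sigma}{\sigma}\deg_\cM\overline{G'}\leq2^n\deg_\cM\overline G,\qquad\text{where }\sigma:=\dim W/(W\cap\Lie G').$$
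\end{proposition}

\begin{proof}
All derivatives are taken along $W$. For $0\leq j\leq n$, let $Z_j\subset G$ be the common zero set of the derivatives of $s$ of order at most $jS$. These sets decrease, contain $0$, and have dimension less than $n$. So some $Z_j$ and $Z_{j+1}$ share a component $Z$ of dimension $\dim Z_j$. Let $G'$ be the identity component of the stabilizer of $Z$.

Let $\mathcal I$ be the ideal generated by the derivatives of order at most $jS$ of the translates $t_z^*s$, for $z\in Z$. Its zero set is $\{x:x+Z\subset Z_j\}$, a finite union of cosets of $G'$. Since $G'+Z\subset Z_{j+1}$, the elements of $\mathcal I$ vanish on $G'$ together with their derivatives of order at most $S$. So $\cO/\mathcal I$ has length at least $\binom{S+\sigma}{\sigma}$ at the generic point of $G'$.

Finally, $\mathcal I\otimes\cM^2$ is generated over $G$ by global sections of $\cM^2$. Indeed, the spaces $H^0(\overline G,\cM^2\otimes t_x^*\cM^{-1})$ form a vector bundle over $G$ and have no base points. So it suffices to differentiate $u_x\cdot t_x^*s\in H^0(\overline G,\cM^2)$ with respect to $x$ at the points of $Z$, for all local sections $u$ of this bundle. B\'ezout's inequality for $\cM^2$ now gives the result.
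\end{proof}

\section{Periods of subspaces of small Hodge defect}

This section is devoted to our main result.

\begin{theorem}\label{main}
Let $A$ be an abelian variety over $\Qb$, and let $U\subset H_1(A,\Q)$ be semistable. Let $\omega\in\C^q$ be a point such that $U_\C$ is defined over the algebraic closure of $\Qb(\omega)$. Then $\omega$ satisfies $MAI(\kappa(U))$.
\end{theorem}

We keep the notation $g,w,c,\delta,\kappa$ of Definition \ref{defect}. By Lemma \ref{finite}, we may assume that $U_\C$ is defined over $\Qb(\omega)$. Take $K$ large enough for all the algebraic data below to be defined over it. In a basis of $V_\dR$, we then have
$$U_\C=\ker X(\omega),$$
for some $c\times2g$ matrix $X$ with entries in $\cO_K[y_1,\dots,y_q]$.

The construction depends on two integers $L\geq D\geq3$. Implied constants do not depend on them.

\subsection{Periodic functions}
Let $A^\natural$ be the universal vector extension of $A$. Its Lie algebra is $V_\dR$, its periods form the lattice $\Lambda:=H_1(A,\Z)$, and it is a torsor over $A$ under a subspace $F^0\subset V_\dR$. Choose an affine neighbourhood $A^\circ$ of $0$, with regular functions $t=(t_1,\dots,t_g)$ that are local parameters at $0$. A trivialization of the torsor gives an $F^0$-equivariant morphism $u:A^\natural|_{A^\circ}\to F^0$ with $u(0)=0$.

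The map $v(z):=z-u(\exp z)$ on $V_\C$ is invariant under $F^0_\C$. So it is a meromorphic map from $\Lie A_\C$ to $V_\C$. It satisfies
\begin{equation}\label{quasi}
v(0)=0,\qquad v(z+\lambda)=v(z)+\lambda\quad(\lambda\in\Lambda),
\end{equation}
and $dv$ is a regular algebraic $1$-form on $A^\circ$, defined over $K$.

For multi-indices $a\in\mathbb N^g$ and $b\in\mathbb N^c$ with $|a|\leq L$ and $|b|\leq D$, put
$$\varphi_{a,b}(y;z):=t(z)^a\,\bigl(X(y)v(z)\bigr)^b.$$
There are $\nu\asymp L^gD^c$ such functions. By \eqref{quasi}, \emph{the functions $\varphi_{a,b}(\omega;\cdot)$ are periodic under $\Gamma:=U\cap\Lambda$.} For an elliptic curve, $X(\omega)v$ is essentially the function $\zeta(z)-\eta_1z/\omega_1$ used by Chudnovsky.

We also fix an ample effective divisor $\Theta$ on $A$ that avoids $0$ and bounds the poles of $t$ and $v$.

\subsection{Injectivity}
Put $n:=2g+c$.

\begin{lemma}\label{inj}
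There are $r>0$ and $C_0\geq1$ such that, if $|y-\omega|\leq r$ and $S:=\lceil C_0LD^{c/g}\rceil$, every nontrivial linear combination of the $\varphi_{a,b}(y;\cdot)$ has a nonzero Taylor coefficient of order at most $nS$ at $0$.
\end{lemma}

\begin{proof}
Choose $r$ such that $X(y)$ has rank $c$ and its kernel satisfies \eqref{ssineq}. Let $G:=A^\natural\times\Ga^c$, let $\pi:\overline G\to A$ be its compactification as a projective bundle, and let $W\subset V_\C\oplus\C^c$ be the graph of $X(y)$.

A nontrivial combination $\sum p_{a,b}\varphi_{a,b}(y;\cdot)$ is the restriction to $W$ of the rational function
$$(x,x')\longmapsto\sum p_{a,b}\,t(x)^a\,\bigl(x'-X(y)u(x)\bigr)^b$$
on $G$, composed with the exponential map. This function is nonzero, since the $t_i$ are algebraically independent. It is a section of $\cM:=\cO(L\pi^*\Theta+D\cN)$, where $\cN$ is a fixed ample effective divisor that avoids $0$ and bounds the poles of $x'$ and $u$. We may take $\cN$ linearly equivalent to $K_{\overline G}$ plus $n+2$ times a very ample divisor. Kodaira vanishing and Castelnuovo--Mumford regularity then show that $\cM$ satisfies the hypothesis of Proposition \ref{zero}.

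Suppose that the Taylor coefficients of order at most $nS$ vanish, and let $G'$ and $\sigma$ be given by that proposition. Put $B:=\pi(G')$, $g':=\dim A/B$ and $n':=\dim G/G'$. Expanding the intersection numbers, and using $L\geq D$, we find
$$\deg_\cM\overline G\ll L^gD^{n-g},\qquad\deg_\cM\overline{G'}\geq L^{\dim B}D^{\dim G'-\dim B}.$$
Hence
\begin{equation}\label{obstr}
S^\sigma\ll L^{g'}D^{n'-g'}.
\end{equation}

The group $G'$ is a vector extension of $B$, so it receives a morphism from $B^\natural$ over $B$. Its composite with the projection to $A^\natural$ is the canonical map, and its composite with the projection to $\Ga^c$ is zero. So $\Lie G'$ contains $V_{B,\C}\oplus0$, and \eqref{ssineq} gives
$$n'-\sigma=\operatorname{codim}(W+\Lie G')\leq\dim V_\C/(\ker X(y)+V_{B,\C})\leq cg'/g.$$
Moreover $\sigma\geq g'$, since $W$ maps onto $\Lie(A/B)$. As $n'\geq1$, these inequalities force $\sigma\geq1$. They also give
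$$L^{g'}D^{n'-g'}\leq L^{g'}D^{\sigma-g'}D^{cg'/g}\leq(LD^{c/g})^\sigma.$$
This contradicts \eqref{obstr} if $C_0$ is large.
\end{proof}

From now on $S$ has this value. Observe that $S^g\asymp\nu$.

\subsection{Arithmetic estimates}\label{arith}
We expand in the parameters $t$ rather than in $z$. This idea of Chudnovsky replaces a factor $\log S$ by $\log D$, and it makes our bound linear in the height.

The derivatives $\partial v/\partial t_i$ are algebraic power series in $t$. By Eisenstein's theorem, after rescaling $t$, the basis of $V_\dR$ and $X$, we may assume that their coefficients lie in $\cO_K$. The conjugates of these coefficients grow at most exponentially. By Euler's identity, the coefficient of $t^\alpha$ in $v$ has denominator dividing $|\alpha|$.

Among positive integers with sum at most $nS$, the $j$-th largest is at most $nS/j$. So the coefficients of order at most $nS$ in a product of at most $D$ coordinates of $v$ have the common denominator
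$$d_{S,D}:=\prod_{j=1}^D\operatorname{lcm}(1,\dots,\lfloor nS/j\rfloor)=e^{O(S\log D)}.$$

Let $\bM$ be the matrix with rows indexed by $|\alpha|\leq nS$ and columns indexed by $(a,b)$, whose entry is $d_{S,D}$ times the coefficient of $t^\alpha$ in $\varphi_{a,b}$. Its entries lie in $\cO_K[y]$ and have degree $O(D)$. Their size is at most $e^\tau$, where $\tau:=C_1S\log D$ for a large constant $C_1$. By Lemma \ref{inj}, $\bM$ satisfies condition (a) of Proposition \ref{criterion}.

\subsection{The approximate rank}
We use a form of the Schwarz lemma of Bombieri and Lang \cite{BL}.

\begin{lemma}\label{schwarz}
Let $\Gamma_0$ be a lattice of full rank in a Hermitian space $P$, and let $\gamma>0$. There is $\gamma'$ such that the following holds for $L\geq1$ and $R$ larger than a constant. If an entire function $f$ on $P$ is bounded by $e^{\gamma LR^2}$ on the ball $|z|\leq2R$, and vanishes to order at least $\gamma'L$ at the points of $\Gamma_0$ in this ball, then $|f|\leq e^{-LR^2}$ on the unit ball.
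\end{lemma}

\begin{proof}
Let $m:=\dim P$, and let $|z_0|\leq1$ with $f(z_0)\neq0$. Let $a(\rho)$ be the area of the divisor of $f$ in the ball of centre $z_0$ and radius $\rho$, divided by that of a hyperplane through $z_0$. For $R/2\leq\rho\leq R$, this ball contains $\gg\rho^{2m}$ disjoint balls of a fixed radius centred on $\Gamma_0$. By Lelong's inequality, each of them carries an area $\gg\gamma'L$. So $a(\rho)\gg\gamma'L\rho^2$. Jensen's formula gives
$$\log|f(z_0)|\leq\gamma LR^2-\int_{R/2}^Ra(\rho)\frac{d\rho}{\rho},$$
which is at most $-LR^2$ for $\gamma'$ large.
\end{proof}

\begin{lemma}\label{rank}
There is $C_2>0$ such that, for $D$ large and all $L\geq D$, the matrix $\bM$ satisfies condition (b) of Proposition \ref{criterion} with $\Upsilon=C_2SD^\kappa$.
\end{lemma}

\begin{proof}
Endow $\Lie A_\C$ with the Hermitian Riemann form of $\Theta$. The canonical theta function $\vartheta$ of $\Theta$ satisfies $\vartheta(0)\neq0$ and
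\begin{equation}\label{theta}
\vartheta(z+\lambda)=\chi(\lambda)\,e^{\pi\langle z,\lambda\rangle+\pi|\lambda|^2/2}\,\vartheta(z)\qquad(\lambda\in\Lambda),
\end{equation}
with $|\chi(\lambda)|=1$. The functions $\vartheta$, $\vartheta t$ and $\vartheta v$ are entire, and they are $O((1+|z|)e^{\pi|z|^2/2})$. So, for $p\in\C^\nu$ with $|p|\leq1$ and for $R\geq1$, the function
$$f:=\vartheta^{2L}\sum p_{a,b}\,\varphi_{a,b}(\omega;\cdot)$$
is entire and is bounded by $e^{\gamma LR^2}$ for $|z|\leq2R+g$. Here $\gamma$ is a constant.

Let $P:=U_\R+JU_\R$. It is a complex subspace of $\Lie A_\C$ of dimension $m=(w+\delta)/2$. Write $z=z'+z''$ with $z'\in P$ and $z''\in P^\perp$, and expand
$$f(z)=\sum_\beta f_\beta(z')\,(z'')^\beta$$
in orthonormal coordinates on $P^\perp$. By Cauchy's inequalities, $|f_\beta|\leq e^{\gamma LR^2}$ for $|z'|\leq2R$. For $\lambda\in\Gamma\subset P$, the factor in \eqref{theta} does not depend on $z''$, and the $\varphi_{a,b}(\omega;\cdot)$ are periodic. So $f_\beta(z'+\lambda)$ is the product of $f_\beta(z')$ and a nowhere vanishing function. In particular, the order of vanishing of $f_\beta$ is invariant under $\Gamma$.

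Complete $\Gamma$ to a lattice $\Gamma_0\simeq\Gamma\oplus\Z^\delta$ of full rank in $P$. The points of $\Gamma_0$ of norm at most $2R$ lie in $O(R^\delta)$ classes modulo $\Gamma$. Let $\mathcal K\subset\C^\nu$ be the space of those $p$ for which every $f_\beta$ with $|\beta|\leq nS$ vanishes to order at least $\gamma'L$ at these points. Its codimension is
$$\ll S^{g-m}L^mR^\delta\ll\nu\,D^{-cm/g}R^\delta.$$
It is at most $\varepsilon\nu$ if we take $R:=\varepsilon'D^{cm/(g\delta)}$, with $\varepsilon'$ a small constant. Since $2m=w+\delta$, we then have
$$LR^2\asymp LD^{c/g}\,D^{cw/(g\delta)}\asymp SD^\kappa.$$

Let $p\in\mathcal K$ with $|p|\leq1$. By Lemma \ref{schwarz}, the Taylor coefficients of $f$ at $0$ of order at most $nS$ are bounded by $e^{O(S)-LR^2}$. Truncate $f$ at this order, multiply by $\vartheta^{-2L}$, and pass to the coordinates $t$. By Cauchy's inequalities on a fixed polydisc, this costs a factor $e^{O(S)}$. Hence $|\bM(\omega)p|\leq e^{O(S\log D)-LR^2}$, which proves the lemma for $D$ large.
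\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Let $Y$ be integral, of dimension $k<\kappa$, degree $d$ and height $h$. By Proposition \ref{criterion}, there is a constant $B$ such that, with $\ell:=D^{k+1}h+D^k\tau d$,
$$B\ell\leq C_2SD^\kappa\quad\Longrightarrow\quad\log\dist(\omega,Y)\geq-B\ell.$$
Take $D:=\lceil C_3\Delta\rceil$, with a constant $C_3$ so large that Lemma \ref{rank} applies and
$$C_2D^{\kappa-k}\geq2BC_1\,d\log D.$$
Then let $L$ be the least integer such that $L\geq D$ and $\tau d\geq Dh$. We get $\ell\leq2D^k\tau d$, so that $B\ell\leq C_2SD^\kappa$.

The minimality of $L$ gives $\tau d\ll Dh+D^{1+c/g}\,d\log D$. Since $d\log D\ll\Delta^{\kappa-k}$, we obtain
$$\ell\ll\Delta^{k+1}h+\Delta^{\kappa+1+c/g}.$$
As $c<2g$, this proves \eqref{MAI}. \qed

\section{Abelian varieties of unitary type and $K3$ surfaces}

We now exhibit semistable subspaces of small defect. The first ones are graphs of isomorphisms that nearly respect the complex structures. The second ones are steps of the filtration of a Clifford algebra.

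\subsection{Abelian varieties of unitary type}\label{unit}
Let $E$ be a CM field. For a CM type $\Phi$, let $V_\Phi$ be the space $E$ with the corresponding Hodge structure of weight $-1$. It is the homology of an abelian variety $A_\Phi$ over $\Qb$.

Let $A$ be an abelian variety of dimension $g$ over $\Qb$, with a unital embedding $E\to\End(A)\otimes\Q$. Put $V:=H_1(A,\Q)$ and $n:=\dim_EV$. Let $p_\sigma$ be the multiplicity of the embedding $\sigma:E\to\C$ in $\Lie A_\C$, so that $p_\sigma+p_{\bar\sigma}=n$.

\begin{theorem}\label{unitary}
Assume that $V$ has no $E$-stable Hodge substructure other than $0$ and $V$, and that $e:=\sum_{\sigma\notin\Phi}p_\sigma$ is positive. Then the period matrix of $H:=\Hom_E(V_\Phi,V)$ satisfies $MAI(g/e)$. So does any point $\omega$ such that $\omega_H$ is algebraic over $\Qb(\omega)$.
\end{theorem}

\begin{proof}
Consider $A\times A_\Phi^n$, of dimension $2g$. Let $U\subset V\oplus V_\Phi^n$ be the graph of an $E$-linear isomorphism. Its dimension and codimension are $2g$. Its defect is the rank of the difference of the two complex structures on $V_\R$. For $\sigma\notin\Phi$, this difference has rank $p_\sigma$ on each of the eigenspaces $V_\sigma$ and $V_{\bar\sigma}$. So $\delta(U)=2e$.

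The group $E^\times$ acts by Hodge automorphisms that preserve $U$. Hence the largest substructure of maximal slope is $E$-stable. Since $V$ and $V_\Phi$ are non-isomorphic simple Hodge structures with $E$-action, this substructure has the form $V_1\oplus V_2$, with $V_1\subset V$ and $V_2\subset V_\Phi^n$. Its intersection with $U$ injects into both $V_1$ and $V_2$, so its slope is at most $1/2$. Thus $U$ is semistable, and $\kappa(U)=g/e$.

An element of $\MT(V\oplus V_\Phi)$ that acts trivially on $H$ acts on $V$ and $V_\Phi$ through the same element of $\Res_{E/\Q}\Gm$. So it preserves $U$. We conclude by Lemma \ref{field} and Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{Picard}
Let $A$ be a simple abelian variety over $\Qb$, on which an imaginary quadratic field acts with signature $(g-e,e)$, where $1\leq e<g/2$. Then the period matrix of $A$ satisfies $MAI(g/e)$.
\end{corollary}

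\begin{proof}
Let $\Phi$ consist of the embedding of multiplicity $g-e$. Comparing Hodge types, we see that $\bigwedge^g_EV\simeq V_\Phi^{\otimes_E(g-2e)}(e)$. The polarization shows that $2\pi i$ lies in $\Qb(\omega_V)$. So the periods of $V_\Phi$, and hence those of $H$, are algebraic over $\Qb(\omega_V)$.
\end{proof}

For instance, let $P\in\Qb[x]$ be separable of degree $12$. The part of the Jacobian of $y^6=P(x)$ on which $\mu_6$ acts by its faithful characters has signature $(9,1)$. Whenever it is simple, its periods satisfy $MAI(10)$.

\subsection{Hodge structures of $K3$ type}\label{K3type}
Let $X$ be a $K3$ surface, a hyperk\"ahler variety with $b_2\geq4$, or a smooth cubic fourfold over $\Qb$. Let $T$ be the transcendental part of $H^2(X,\Q(1))$, or of $H^4(X,\Q(2))$ in the last case, and put $N:=\dim T$. The Kuga--Satake and Beauville--Donagi correspondences are absolute Hodge. So $T$ belongs to $\cA$, and $\omega_T$ is its period matrix as a piece of the cohomology of $X$; see \cite[Section 5.2]{BC}.

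By Zarhin \cite{Za}, $T$ is irreducible, and one of the following holds.
\begin{itemize}
\item[(R)] $\End(T)$ is a totally real field $F$, we have $m:=\dim_FT\geq3$, and $\MT(T)=\Res_{F/\Q}SO(T)$.
\item[(C)] $\End(T)$ is a CM field $E$, with maximal real subfield $F$, and $\MT(T)=\Res_{F/\Q}U(T)$.
\end{itemize}
Put $f:=[F:\Q]$. For $l\geq1$, define
$$\beta_l:=4^{-l}\binom{2l}{l},\qquad\kappa_{2l+1}:=\beta_l^{-1}-\beta_l,\qquad\kappa_{2l+2}:=\beta_l^{-1}.$$

\begin{theorem}\label{K3}
The matrix $\omega_T$ satisfies $MAI(f\kappa_m)$ in case {\rm(R)}, and $MAI(N/2)$ in case {\rm(C)}. In particular, it satisfies $MAI(\sqrt N)$ if $N\geq4$, and $MAI(\kappa)$ for some $\kappa>5$ if $N\geq18$.
\end{theorem}

\begin{proof}
\emph{Case} (C). We use van Geemen's half twist \cite{vG}. Let $\sigma_0$ be the embedding through which $E$ acts on $T^{-1,1}$, and choose a CM type $\Phi$ with $\sigma_0\notin\Phi$. Then $V:=T\otimes_EV_\Phi$ is polarizable of type $\{(-1,0),(0,-1)\}$. By Lemma \ref{descent}, it comes from an abelian variety over $\Qb$, of dimension $N/2$. Theorem \ref{unitary} applies to it, with $e=1$ and $H=T$.

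\emph{Case} (R): \emph{the abelian variety.} We use the Kuga--Satake construction over $F$, in the manner of \cite[2.3]{D79}. Let $\Cl=\Cl^+\oplus\Cl^-$ be the Clifford algebra of $T$ over $F$. Put $k:=\lfloor m/2\rfloor-1$, let $\Cl^\epsilon$ be the part that has the parity of $k$, and choose a quadratic CM extension $E$ of $F$. Define
$$V:=\Cl^\epsilon\otimes_FE.$$
The group $\mathcal G:=\Res_{F/\Q}\GSpin(T)\times\Res_{E/\Q}\Gm$ acts on $V$ by left multiplication, and on $T$ through $SO(T)$.

Let $\sigma_0$ be the real place of $F$ that carries $T^{-1,1}$. Let $e_1,e_2$ be an orthogonal basis of the real plane underlying $T^{-1,1}\oplus T^{1,-1}$, normalized so that $(e_1e_2)^2=-1$. On $V_\R=\bigoplus_\sigma V\otimes_{F,\sigma}\R$, let $J$ be left multiplication by $e_1e_2$ at $\sigma_0$. At each other place, let $J$ be multiplication by a square root of $-1$ in $E\otimes_{F,\sigma}\R$.

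This complex structure comes from a morphism $\mathbb S\to\mathcal G_\R$, which induces the given Hodge structure on $T$ if $e_1,e_2$ are suitably ordered. Modulo homotheties, it takes values in the product of $\Res_{F/\Q}\Spin(T)$ and the torus of elements of $E$ of norm $1$ over $F$. As $T$ is definite away from $\sigma_0$, conjugation by $J$ is a Cartan involution of this product. So $V$ is polarizable. The derived group of $\MT(V)$ is $\Res_{F/\Q}\Spin(T)$. By Lemma \ref{descent}, $V$ comes from an abelian variety over $\Qb$, of dimension $g=2^{m-1}f$.

\emph{The subspace.} Let $U\subset V$ be the $E$-span of the products of $j$ vectors of $T$, for $j\leq k$ and $j\equiv k\pmod 2$. Its dimension over $\Q$ is $2fw_k$, where
$$w_k=\sum_{j\leq k,\ j\equiv k\,(2)}\binom mj=\sum_{j\leq k}\binom{m-1}{j}.$$
Away from $\sigma_0$, it is stable under $J$. At $\sigma_0$, complete $e_1,e_2$ to an orthogonal basis, and consider the monomials $e_I$ that span $U$. The product $e_1e_2e_I$ leaves $U$ exactly when $|I|=k$ and $I$ contains neither $1$ nor $2$. So $\delta(U)=2\binom{m-2}{k}$. In other words, $U$ is a Hamming ball of nearly half the total volume, and only a part of its boundary contributes to the defect.

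\emph{Semistability.} Like every Hodge substructure, $V^{\max}$ is stable under left multiplication by $\Spin(T)(F)$. Right multiplication by this group acts by Hodge automorphisms. So conjugation by this group permutes the Hodge substructures. It also preserves $U$, and therefore $V^{\max}$. The same holds for multiplication by $E^\times$. Since $\Spin(T)(F)$ spans $\Cl^+$, the space $V^{\max}$ is a sub-bimodule of $V$ over $\Cl^+\otimes_FE$. Conversely, every sub-bimodule is a Hodge substructure.

If $m$ is odd, $V$ is a simple bimodule, so $V^{\max}=V$. If $m$ is even, $V$ becomes, over an algebraic closure of $E$, the sum of two non-isomorphic simple bimodules. Conjugation by an anisotropic vector of $T$ exchanges them. It permutes the sub-bimodules and preserves $U$, so it preserves $V^{\max}$. Again $V^{\max}=V$.

\emph{Conclusion.} We have
$$\kappa(U)=f\,\frac{w_k(2^{m-1}-w_k)}{2^{m-2}\binom{m-2}{k}}.$$
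If $m=2l+2$, then $w_k=2^{m-2}$ and $\binom{m-2}{k}=2^{m-2}\beta_l$. If $m=2l+1$, then $w_k=2^{m-2}(1-\beta_l)$ and again $\binom{m-2}{k}=2^{m-2}\beta_l$. In both cases $\kappa(U)=f\kappa_m$. The identity component of the kernel of $\mathcal G\to GL(T)$ acts on $V$ through $\Res_{E/\Q}\Gm$, which preserves $U$. So Lemma \ref{field} and Theorem \ref{main} apply.

Finally, the classical inequality $\beta_l^{-2}\geq3l+1$ gives $\kappa_m\geq\sqrt m$ for $m\geq4$. Hence $f\kappa_m\geq\sqrt{fN}$ for $m\geq4$, while $f\kappa_3=N/2$. The last assertions follow, since $\kappa_m\geq\kappa_{18}=65536/12870>5$ for $m\geq18$.
\end{proof}

\section{De Rham--Betti classes on powers of $K3$ surfaces}

We come back to the conjectures $GPC^k$ of \cite{BC}. For $H$ in $\cA$, let $G_\dRB(H)\subset\MT(H)$ be the Tannakian group of its de Rham--Betti realization. It is connected and reductive \cite{KSV}, and its dimension is at least the transcendence degree of $\Qb(\omega_H)$. If it equals $\MT(H)$, the de Rham--Betti classes in all tensor constructions on $H$ are Hodge classes.

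\subsection{The abelian quotient of the Mumford--Tate group}

\begin{proposition}\label{CM}
If $H\in\cA$ has a commutative Mumford--Tate group, then $G_\dRB(H)=\MT(H)$. Consequently, for any $H\in\cA$, the group $G_\dRB(H)$ maps onto $\MT(H)/\MT(H)^\der$.
\end{proposition}

\begin{proof}
Choose a Galois CM field $E$, of degree $2f$, that splits the torus $\MT(H)$. Let $\Phi$ and $\Phi'$ be CM types of $E$ that differ at exactly one place, and put $H':=H\oplus V_\Phi\oplus V_{\Phi'}$. The torus $\MT(H')$ is generated by the conjugates of the Hodge cocharacter under $\mathrm{Gal}(E/\Q)$. These form $f$ pairs, each of which adds up to the weight. So $\dim\MT(H')\leq f+1$.

Theorem \ref{unitary} applies to $V_{\Phi'}$ with $e=1$. So the image of $G_\dRB(H')$ in $\MT(\Hom_E(V_\Phi,V_{\Phi'}))$ has dimension at least $f$. This image is anisotropic, since it consists of elements $x$ with $x\bar x=1$. As $\pi$ is transcendental, $G_\dRB(H')$ also maps onto $\MT(\Q(1))=\Gm$. Its dimension is thus at least $f+1$. Hence $G_\dRB(H')=\MT(H')$, and the same holds for $H$.

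The second assertion follows from the first, applied to a faithful representation of $\MT(H)/\MT(H)^\der$.
\end{proof}

\subsection{The derived group}
We need two classical facts from representation theory.

\begin{lemma}\label{orth}
Let $G\subset SO_m(\C)$, with $m\geq3$ and $m\neq5$, be connected and reductive. If $G$ has no nonzero invariant in $\bigwedge^j\C^m$ for $0<j<m$, then $G=SO_m(\C)$.
\end{lemma}

\begin{proof}
For $m=3,4$, every proper connected reductive subgroup fixes a vector or a bivector. Let $m>5$. We may assume that a compact form $\mathfrak k$ of $\Lie G$ lies in $\mathfrak{so}_m(\R)=\bigwedge^2\R^m$. For $x,y\in\R^m$, define $[x,y]\in\mathfrak k$ by $\langle[x,y],a\rangle=\langle ax,y\rangle$ for all $a\in\mathfrak k$.

The obstruction to the Jacobi identity on $\mathfrak k\oplus\R^m$ is a $\mathfrak k$-invariant alternating $4$-form on $\R^m$, so it vanishes. We obtain a compact semisimple Lie algebra with an involution. The corresponding simply connected compact symmetric space has real cohomology $(\bigwedge^\bullet\R^m)^{\mathfrak k}$, which is that of a sphere. By a theorem of Kostant and Wolf \cite[Theorem 1]{Wo}, such a space is a round sphere or $SU(3)/SO(3)$. The latter has dimension $5$, so $\mathfrak k=\mathfrak{so}_m(\R)$.
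\end{proof}

\begin{lemma}\label{lin}
Let $n$ be even, and let $\fg\subset\mathfrak{sl}_n(\C)$ be semisimple. If every $\bigwedge^j\C^n$ is irreducible under $\fg$, then $\fg=\mathfrak{sl}_n(\C)$.
\end{lemma}

\begin{proof}
Each $\bigwedge^j\C^n$ has a single highest weight line. So a Borel subalgebra of $\fg$ stabilizes only one subspace of $\C^n$ in each dimension. The eigenvalues of the semisimple element of a principal $\mathfrak{sl}_2\subset\fg$ are therefore simple. They have the same parity, since $\C^n$ is irreducible under $\fg$. So this $\mathfrak{sl}_2$ acts irreducibly on $\C^n$. For $n$ even, Dynkin's classification then leaves only $\mathfrak{sl}_2$, $\mathfrak{sp}_n$ and $\mathfrak{sl}_n$ as possibilities for $\fg$; see \cite[Chapter 11]{Ka}. For $n>2$, the first two are reducible on $\bigwedge^2\C^n$.
\end{proof}

Let $X$ and $T$ be as in \ref{K3type}. Call $T$ \emph{exceptional} if $\dim_FT=5$ in case (R), or if $\dim_ET$ is odd and at least $3$ in case (C).

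\begin{theorem}\label{dRB}
If $T$ is not exceptional, then $G_\dRB(T\oplus\Q(1))=\MT(T\oplus\Q(1))$.
\end{theorem}

\begin{proof}
Denote the two groups by $G\subset M$. By Proposition \ref{CM}, it suffices to show that $\fg:=\Lie G^\der_\C$ equals $\Lie M^\der_\C$.

Let $A$ be the Kuga--Satake variety whose homology is the full Clifford algebra of $T$ over $\Q$. Left multiplication embeds $\bigwedge^\bullet T$ in $\End(H_1(A,\Q))$ as a Hodge substructure. The de Rham--Betti classes in $\End(H_1(A,\Q))$ come from endomorphisms of $A$ \cite[Section 3.3]{BC}. So \emph{$G$ and $M$ have the same invariants in $\bigwedge^\bullet T_\C$.}

Decompose $T_\C=\bigoplus_\sigma T_\sigma$ under $\End(T)$. In case (R), Lemma \ref{orth} shows that $\fg$ maps onto each $\mathfrak{so}(T_\sigma)$. In case (C), we may assume that $\dim_ET$ is even, since otherwise $M$ is a torus. As $T_{\bar\sigma}$ is dual to $T_\sigma$, the space $\End(\bigwedge^jT_\sigma)$ lies in $\bigwedge^{2j}T_\C$. So $\bigwedge^jT_\sigma$ is irreducible under $G$, and Lemma \ref{lin} shows that $\fg$ maps onto each $\mathfrak{sl}(T_\sigma)$.

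Now let $\mathfrak s$ and $\mathfrak s'$ be simple factors of $\Lie M^\der_\C$ attached to different places of $F$. The representation $\mathfrak s\otimes\mathfrak s'$ occurs in $\bigwedge^4T_\C$ and has no $M$-invariant, hence no $G$-invariant. So the image of $\fg$ in $\mathfrak s\times\mathfrak s'$ is not the graph of an isomorphism. By Goursat's lemma, it is the whole product. A subalgebra of a product of simple Lie algebras that maps onto every pair of factors is the whole product, and the theorem follows.
\end{proof}

\begin{corollary}\label{powers}
Let $X$ be a CM abelian variety, or a $K3$ surface or a smooth cubic fourfold over $\Qb$ for which $T$ is not exceptional. Then, for all $n$, $j$ and $k$, the de Rham--Betti classes in $H^j(X^n,\Q(k))$ are Hodge classes, and they vanish unless $j=2k$. In particular, $GPC^k(X^n)$ is equivalent to the Hodge conjecture for $X^n$ in codimension $k$.
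\end{corollary}

\begin{proof}
The cohomology of $X^n$ lies in the Tannakian category generated by $H_1(X,\Q)$ in the first case, and by $T\oplus\Q(1)$ in the others.
\end{proof}

The corollary applies to every $K3$ surface whose Picard number lies in
$$\{1,3,5,6,9,11,13,14,15,18,19,20\}.$$
Proofs of the Hodge conjecture for CM abelian varieties and for products of $K3$ surfaces have been announced in \cite{O2,O3}. Granting them, $GPC^k(X^n)$ holds for all $k$ and $n$ when $X$ is a CM abelian variety or a $K3$ surface as in the corollary.

The exceptional cases correspond to the irreducible subgroups $SO_3\subset SO_5$ and $SO_n\subset SL_n$ with $n$ odd. Our arguments do not exclude them.

\end{document}
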